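\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{que}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\Hameo}{\mathrm{Hameo}}
\newcommand{\Cal}{\mathrm{Cal}}
\newcommand{\Ru}{\mathrm{Ru}}
\newcommand{\BV}{\mathrm{BV}}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}

\begin{document}
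\title{The two-term Weyl law for area-preserving homeomorphisms of bounded variation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the subleading asymptotics of link spectral invariants for area-preserving maps of the disc which are not smooth. We show that the Calabi and Ruelle invariants are defined for every compactly supported area-preserving homeomorphism of bounded variation, and that every such map satisfies the two-term Weyl law. The error in the one-term law is bounded by an absolute constant times the total variation of the map. The hypothesis is sharp in the H\"older and Sobolev scales.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Link spectral invariants of homeomorphisms}

Let $\D$ be an open disc of area $\frac12$, viewed as a hemisphere in a sphere of area $1$, and let $G=\Homeo_{\mathrm c}(\D,\omega)$ be its group of compactly supported area-preserving homeomorphisms. Cristofaro-Gardiner, Humili\`ere, Mak, Seyfaddini and Smith \cite{CGHMSS1} used Lagrangian links to construct $C^0$-continuous quasimorphisms $f_k:G\to\R$. On diffeomorphisms these satisfy a Weyl law: they converge to the Calabi invariant $\Cal$.

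The next term was studied in \cite[Thm.~1.3]{CGHMSS2}. It is shown there that $k(f_k(\varphi)-\Cal(\varphi))$ is bounded when $\varphi$ is smooth, and that
\begin{equation}\label{eq:twoterm}
\lim_{k\to\infty}k\big(f_k(\varphi)-\Cal(\varphi)\big)=\Cal(\varphi)-\tfrac12\Ru(\varphi)
\end{equation}
when $\varphi$ is generated by a smooth autonomous Hamiltonian with finitely many critical values. Here $\Ru$ is the Ruelle invariant. For some hameomorphisms, on the other hand, the sequence is unbounded. This contrast is the reason why the kernel of Calabi on $\Hameo(\D,\omega)$ is not simple \cite[Thm.~1.2]{CGHMSS2}, and one would like to know where it sets in.

\begin{que}
How regular must $\varphi\in G$ be for its subleading asymptotics to be bounded, and for \eqref{eq:twoterm} to hold?
\end{que}

The proof of boundedness in \cite{CGHMSS2} rests on Banyaga's simplicity theorem. It therefore requires smoothness, and it gives no explicit bound in terms of $\varphi$.

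\subsection{A two-term Weyl law}

Let $G_{\BV}\subset G$ be the set of maps of \emph{bounded variation}, that is, those whose distributional derivative $D\varphi$ is a measure, and write $\|D\varphi\|=|D\varphi|(\D)$ for its mass. This set contains all elements of $G$ which are $C^1$, Lipschitz, or of Sobolev class $W^{1,1}$. In these cases $\|D\varphi\|$ is the $L^1$ norm of the derivative.

We must first make sense of the right hand side of \eqref{eq:twoterm}. For $x\neq z$, let $\Theta_\varphi(x,z)$ be the number of turns made by the vector $\varphi_t(z)-\varphi_t(x)$ along an isotopy from the identity to $\varphi$, and set
\[
\Theta^*_\varphi(x)=\sup_{z\neq x}|\Theta_\varphi(x,z)|.
\]

\begin{thm}\label{t:max}
There is an absolute constant $C$ such that $\int_\D\Theta^*_\varphi\le C\|D\varphi\|$ for all $\varphi\in G_{\BV}$.
\end{thm}

Consequently Fathi's formula $\Cal(\varphi)=\frac12\iint\Theta_\varphi$ and the usual definition of $\Ru(\varphi)$ both make sense on $G_{\BV}$; see Section~\ref{ss:winding}. Our main result is the following.

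\begin{thm}\label{t:main}
Let $\varphi\in G_{\BV}$.
\begin{enumerate}
\item There are absolute constants $C$ and $k_0$ such that, for all $k\ge k_0$,
\[
\big|kf_k(\varphi)-(k+1)\Cal(\varphi)\big|\le C\|D\varphi\|.
\]
\item The two-term Weyl law \eqref{eq:twoterm} holds for $\varphi$.
\end{enumerate}
\end{thm}

We do not assume that $\varphi$ has a Hamiltonian or that its iterates have bounded variation, and the measure $D\varphi$ may have a singular part. The case of the second item in which $\varphi$ is smooth is \cite[Question~1.5]{CGHMSS2}.

\subsection{Sharpness}

Neither the hypothesis nor the conclusions leave much room for improvement.

\begin{thm}\label{t:sharp}
\begin{enumerate}
\item Let $\varpi,\Phi:[0,\infty)\to[0,\infty)$ be increasing, with $\varpi(t)/t\to\infty$ as $t\to0$ and $\Phi(t)/t\to0$ as $t\to\infty$. There is a hameomorphism $\varphi\in G$, smooth away from one point, such that $\varphi^{\pm1}$ have modulus of continuity $O(\varpi)$, the integral $\int_\D\Phi(\|\nabla\varphi\|)$ is finite, and $k(f_k(\varphi)-\Cal(\varphi))\to-\infty$.
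\item For every positive sequence $\eps_k\to0$, there is a $C^1$ diffeomorphism in $G$ for which the remainder in \eqref{eq:twoterm} is not $O(\eps_k)$.
\item In Theorem~\ref{t:main}(1), no sublinear function of $\|D\varphi\|$ can replace $C\|D\varphi\|$.
\end{enumerate}
\end{thm}

Thus one derivative in $L^1$ suffices for the two-term law, while boundedness already fails for a map lying in $C^\alpha$ and $W^{\alpha,p}$ for all $\alpha<1$ and all $p$.

\subsection{Consequences for the group of homeomorphisms}

Recall from \cite[Sec.~4]{CGHMSS2} the proper normal subgroup $N(\D)$ of $\ker(\Cal)\subset\Hameo(\D,\omega)$, which consists of the elements for which $kf_k$ is bounded.

\begin{cor}
\begin{enumerate}
\item Two elements of $G_{\BV}$ which are conjugate in $G$ have the same Calabi invariant and the same Ruelle invariant.
\item The group $N(\D)$ contains every element of $\ker(\Cal)$ which is a product of conjugates of elements of $G_{\BV}$ and their inverses.
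\end{enumerate}
\end{cor}

\begin{proof}
The $f_k$ are conjugation invariant, which gives the first item. They have defect at most $2/k$, so the maps for which $k(f_k-c)$ is bounded for some $c\in\R$ form a normal subgroup of $G$. This subgroup contains $G_{\BV}$. On $\Hameo(\D,\omega)$ one has $f_k\to\Cal$ \cite[Sec.~5.1]{CGHMSS2}, so $c=0$ on $\ker(\Cal)$.
\end{proof}

For diffeomorphisms the first item is a theorem of Gambaudo and Ghys \cite{GG}.

\subsection{Earlier work and what remains open}

Mak and Trifa \cite{MT} extended the non-simplicity results of \cite{CGHMSS2} to all genera. Edtmair \cite{Ed} proved that the subleading asymptotics are bounded in all genera for smooth Hamiltonians, again using Banyaga's theorems. He also showed that the related property of packing stability fails for a domain whose boundary has regularity just below $C^2$. Theorem~\ref{t:sharp}(1) is an elementary counterpart of that example, and is a variation on the twist of \cite[Sec.~4.1]{CGHMSS2}. Fathi \cite{Fa} extended the Calabi invariant to Lipschitz maps, and rotation estimates for bi-Lipschitz and quasiconformal maps are proved in \cite{AIPS}.

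We treat only the disc, which is the setting of \eqref{eq:twoterm} in \cite{CGHMSS2}. We do not prove the analogue for general homeomorphisms of bounded variation of the sphere.

\subsection{Themes of the proofs and organization of the paper}

From Floer theory we use only the formal properties recalled in Section~\ref{s:prelim}. Theorem~\ref{t:max} is proved in Section~\ref{s:max}, by sorting the intersections of $\varphi(\ell)$ with $\ell'$, for lines $\ell,\ell'$, according to their winding.

In Section~\ref{s:perm} we compute $f_k$ for a map which permutes small discs, in terms of the linking number of the resulting braid. That link invariants detect this number was discovered by Morabito \cite{Mo}.

Section~\ref{s:braids} is the core of the paper. We tile a region by cells of area $\frac1{k+1}$ and, as in Lax's approximation theorem \cite{Lax}, match each cell with a cell which its image meets. We then deform the map to one which permutes discs, using Liouville flows of the kind familiar from Biran's decompositions \cite{Bi}. The cost of the deformation is governed by intersection numbers, in the spirit of Khanevsky's bound for Hofer's distance \cite{Kh}. Its Hamiltonian is a height function of the matching, as in the theory of dimers \cite{Th}, and has mean zero if the matching is chosen at random.

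In Section~\ref{s:weyl} we deduce Theorem~\ref{t:main}. Square tilings give the first item. For the second we use tilings adapted to $n$ consecutive applications of $\varphi$, obtain an error independent of $n$, and divide by $n$. Theorem~\ref{t:sharp} is proved in Section~\ref{s:sharp}.

\section{Preliminaries}\label{s:prelim}

\subsection{Basic notions}

We identify the sphere minus a pole with the round open disc $\Omega\subset(\R^2,\omega=dx\wedge dy)$ of area $1$, so that $\D$ is the concentric disc of area $\frac12$. Maps are extended to the plane by the identity. We write $|V|$ for the area of $V$, measure angles in full turns, and use the convention $\omega(X_H,\cdot)=dH$. The letter $C$ denotes absolute constants. Throughout,
\[
N=k+1,\qquad \lambda=1/N,\qquad r=\sqrt\lambda .
\]
\emph{Polar coordinates} on a disc are the functions $a=\pi|x|^2$ and $\vartheta\in\R/\bZ$, transported from a round disc by an area-preserving diffeomorphism. Thus $\omega=da\wedge d\vartheta$. The time-one map of a Hamiltonian $h(a)$ is a \emph{twist}; it rotates each circle by $-h'(a)$.

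We use two standard facts. First, by the theorems of Schoenflies and Oxtoby--Ulam \cite{OU}, a homeomorphism between the boundaries of two Jordan discs of equal area extends to an area-preserving homeomorphism, provided the boundaries have measure zero. Second, an area-preserving homeomorphism with compact support in an open planar set is a uniform limit of area-preserving diffeomorphisms with compact support in that set \cite{Oh,Si}.

\subsection{The link quasimorphisms}

A \emph{monotone link} is a union of $k$ disjoint circles $L_1,\dots,L_k$ in the sphere whose complementary regions all have area $\lambda$. If $\psi$ is the time-one map of a Hamiltonian $H$ with compact support in $\Omega$, we put $Z(\psi)=k\mu_k(H)$, where $\mu_k$ is the homogenized link spectral invariant.

\begin{thm}[{\cite[Thms.~7.6, 7.7]{CGHMSS1}; see \cite[Sec.~2.2]{CGHMSS2}}]\label{t:Z}
\leavevmode
\begin{enumerate}
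\item $Z$ is a homogeneous quasimorphism on $\Diff_{\mathrm c}(\Omega,\omega)$ of defect at most $2$.
\item (Lagrangian control) For every monotone link,
\[
\sum_i\int_0^1\min_{L_i}H_t\,dt\le Z(\phi^1_H)\le\sum_i\int_0^1\max_{L_i}H_t\,dt .
\]
\item On $\Diff_{\mathrm c}(\D,\omega)$ we have $Z=kf_k$, and this function extends continuously to $G$.
\end{enumerate}
\end{thm}

We write $Z$ for the extension as well. Being a homogeneous quasimorphism, $Z$ is invariant under conjugation and additive on commuting elements. The isotopy $(\phi_H^t)^{-1}$ is generated by $-H_t\circ\phi^t_H$, so Lagrangian control also holds with each $L_i$ replaced by the \emph{moving} circle $\phi^t_H(L_i)$.

For a twist with compactly supported profile $h$, a link containing the circles $\{a=i\lambda\}$ gives
\begin{equation}\label{eq:twist}
Z=\sum_{i\ge1}h(i\lambda).
\end{equation}
By continuity, this remains true in $G$ when $h$ is only $C^1$.

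\subsection{Homeomorphisms of bounded variation}

Let $\varphi\in G_{\BV}$. Since $D\varphi(\D)=\frac12\id$, the number $\|D\varphi\|$ is bounded below by a positive absolute constant. We need three facts; see \cite[Ch.~3]{AFP} for background.

First, $\varphi$ has bounded variation on almost every line. By the Gehring--Lehto theorem \cite{GL} it is therefore differentiable almost everywhere. Its derivative $\nabla\varphi$ lies in $\mathrm{SL}(2,\R)$, and $D\varphi=\nabla\varphi\,dx+D^s\varphi$ with $D^s\varphi$ singular.

Second, by Alberti's theorem \cite{Al}, the matrix $\nu=dD\varphi/d|D\varphi|$ has rank one at $|D^s\varphi|$-almost every point.

Third, let $\xi,\eta$ be non-zero linear functions and let $V$ be a Borel set. Slicing $D\varphi$ along the lines $\{\xi=s\}$ and applying Banach's indicatrix formula on each line gives
\begin{equation}\label{eq:count}
\iint\#\{x\in V:\ \xi(x)=s,\ \eta(\varphi(x))=t\}\,ds\,dt=|d\xi\wedge d(\eta\circ\varphi)|(V).
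\end{equation}
A function of one variable has only countably many local extreme values. So for almost every pair of lines $\ell,\ell'$ the set $\varphi(\ell)\cap\ell'$ is finite, and each of its points is a \emph{crossing}, at which $\varphi(\ell)$ passes from one side of $\ell'$ to the other. We call such pairs \emph{generic}.

\subsection{The Calabi and Ruelle invariants}\label{ss:winding}

For a compactly supported homeomorphism $g$ of the plane, $\Theta_g(x,z)$ is the continuous determination of the angle from $z-x$ to $g(z)-g(x)$ which vanishes when both points are far away. It satisfies
\begin{equation}\label{eq:cocycle}
\Theta_{gh}(x,z)=\Theta_h(x,z)+\Theta_g(h(x),h(z)).
\end{equation}
If $g\in G$ and $z\notin\D$, then $|\Theta_g(x,z)|<\frac12$ and $\int_\D\Theta_g(x,z)\,dx=0$, because $\arg(\cdot-z)$ has a continuous branch on $\D$. Granting Theorem~\ref{t:max}, we define on $G_{\BV}$
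\[
\Cal(\varphi)=\frac12\iint_{\D\times\D}\Theta_\varphi .
\]
Here $\D$ may be replaced by any larger bounded region. For smooth maps this is the usual invariant $\int_0^1\int H\,\omega\,dt$ \cite{Fa,GG}.

At almost every $x$, all the iterates $\varphi^n$ are differentiable. Then $\Theta_{\varphi^n}(x,x+tv)$ converges as $t\to0^+$, and the limits for different unit vectors $v$ differ by at most $\frac12$. Let $\theta_n(x)$ be the limit for $v=(1,0)$. By \eqref{eq:cocycle},
\begin{equation}\label{eq:theta}
|\theta_n|\le\sum_{j=0}^{n-1}\Theta_\varphi^*\circ\varphi^j,\qquad |\theta_{n+p}-\theta_n-\theta_p\circ\varphi^n|\le\tfrac12 .
\end{equation}
Hence the \emph{Ruelle invariant}
\[
\Ru(\varphi)=\lim_{n\to\infty}\frac1n\int_\D\theta_n
\]
exists. For smooth maps this is the classical definition. For a twist it equals $h(0)$.

\section{A maximal inequality for the winding}\label{s:max}

In this section we prove Theorem~\ref{t:max}. Write $\Theta=\Theta_\varphi$.

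Let $(\ell,\ell')$ be generic. We also call the points of $\ell\cap\varphi^{-1}(\ell')$ crossings. The angles which rotate $\ell$ to a line parallel to $\ell'$ cut $\R$ into open intervals of length $\frac12$. Let $x$ be a crossing, and let $y,z\in\ell$ vary on opposite sides of $x$, with no other crossing in $[y,z]$. Then $\varphi(z)-\varphi(y)$ is never parallel to $\ell'$, so $\Theta(y,z)$ remains in one of these intervals. We call its midpoint the \emph{level} of $x$.

\begin{lem}\label{l:level}
If $y,z\in\ell$ and $\ell'$ separates $\varphi(y)$ from $\varphi(z)$, then $[y,z]$ contains a crossing whose level differs from $\Theta(y,z)$ by less than $\frac14$.
\end{lem}

\begin{proof}
We prove this for all compactly supported homeomorphisms, by induction on the odd number $q$ of crossings in $[y,z]$. The case $q=1$ is the definition.

Let $q>1$. Each arc of $\varphi([y,z])$ between consecutive crossings bounds a half-disc together with a segment of $\ell'$. We claim that one of these half-discs contains neither $\varphi(y)$ nor $\varphi(z)$. Otherwise the half-discs on each side of $\ell'$ are nested around the endpoint lying on that side. Each endpoint is then joined directly to the middle one of the $q$ points on $\ell'$. That point is thus both the first and the last crossing, a contradiction.

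Take an innermost half-disc containing neither endpoint, and push its arc across $\ell'$ by an isotopy supported near the half-disc. This removes two crossings. The isotopy fixes neighborhoods of the endpoints and of the other crossings of $\varphi([y,z])$, so it changes neither $\Theta(y,z)$ nor their levels. The induction hypothesis now applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:max}]
Let $d\ell$ be the invariant measure on lines, normalized so that the lines separating two points have measure equal to their distance. For $i\in\bZ$ define a measure on $\ell$ by
\[
\sigma_{i,\ell}(I)=\int\#\{\text{crossings in }I\cap\D\text{ with level in }(i-\tfrac14,i+\tfrac14)\}\,d\ell',
\]
and put $m_i=\int\sigma_{i,\ell}(\ell)\,d\ell$. By \eqref{eq:count}, $\sum_im_i\le C\|D\varphi\|$. Define $m_i'$ in the same way for $\varphi^{-1}$. The crossings of $(\ell',\ell)$ for $\varphi^{-1}$ correspond bijectively to those of $(\ell,\ell')$ for $\varphi$, so also $\sum_im'_i\le C\|D\varphi\|$.

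Fix $i\ge1$, and let $V_i$ be the set of $x\in\D$ such that $\Theta(x,z_0)>i+1$ for some $z_0$. We claim that if $x\in V_i$, then every ray from $x$ contains a point $z$ with $\Theta(x,z)=i$. Indeed, let $\varphi(z)$ run counterclockwise around the circle centered at $\varphi(x)$, starting at $\varphi(z_0)$. Then $z$ winds once around $x$, so it reaches the ray at a moment when $\arg(z-x)$ has increased by less than $1$. At that moment $\Theta(x,z)>i$. Since $\Theta(x,z)\to0$ as $z\to\infty$, the claim follows. The point found lies in $\D$.

Since $i$ is an integer, $\varphi(z)-\varphi(x)$ has the same direction as $z-x$. Therefore each $x\in V_i$ satisfies one of the following.
\begin{enumerate}[(a)]
\item For at least half of the directions $e$, there is $z\in x+\R_+e$ with $\Theta(x,z)=i$ and $|\varphi(z)-\varphi(x)|\ge|z-x|$.
\item The same holds for $\varphi^{-1}$ at the point $\varphi(x)$, with $-i$ in place of $i$.
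\end{enumerate}
In case (a), Lemma~\ref{l:level} gives $\sigma_{i,\ell}([x,z])\ge|z-x|$ on $\ell=x+\R e$, apart from a null set of lines. By the one-dimensional maximal inequality, the points of $\ell$ which are endpoints of such an interval have length at most $C\sigma_{i,\ell}(\ell)$. Integrating over $\ell$, the points satisfying (a) have area at most $Cm_i$. As $\varphi$ preserves area, those satisfying (b) have area at most $Cm'_{-i}$.

Thus $\sum_{i\ge1}|V_i|\le C\|D\varphi\|$. Negative values of $\Theta$ are treated in the same way, and the theorem follows.
\end{proof}

\section{Maps which permute discs}\label{s:perm}

Let $B\subset\Omega$ be a convex polygon, and let $D_1,\dots,D_m$ be disjoint smooth closed discs of area $\lambda$ in its interior, with interior points $c_i\in D_i$. Assume that $m\ge3$ and $|B|<(m+1)\lambda$, and put $\Sigma=B\setminus\bigcup D_i$. The circles $\partial D_i$ can be completed to a monotone link by $k-m$ circles outside $B$. For $s\in\Diff_{\mathrm c}(\operatorname{int}B,\omega)$ permuting the pairs $(D_i,c_i)$, set
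\[
P(s)=\lambda\sum_{i<j}\Theta_s(c_i,c_j)+\sum_i\int_\Sigma\Theta_s(c_i,z)\,dz .
\]
By \eqref{eq:cocycle}, $P$ is a homomorphism.

\begin{prop}\label{p:perm}
If some power of $s$ is the identity near the discs, then $Z(s)=P(s)$.
\end{prop}

\begin{proof}
By homogeneity we may assume that $s$ is the identity near the discs. It suffices to prove $Z(s)\ge P(s)$, since we can then apply this to $s^{-1}$.

Call a map \emph{good} if, for each $\eps>0$, it is generated by a Hamiltonian $H$ supported in $B$ with $\sum_i\int\min_{\partial D_i}H_t\,dt\ge P-\eps$. Concatenating Hamiltonians shows that products of good maps are good. Good maps satisfy $Z\ge P$ by Lagrangian control.

Suppose that $H_t$ is constant on each $\partial D_i$ and that its flow fixes each $c_i$. By Stokes' theorem,
\[
\int_\Sigma\Theta_{\phi^1_H}(c_i,z)\,dz=\int_0^1\!\!\int_\Sigma d\arg(\cdot-c_i)\wedge dH_t\;dt=\int_0^1H_t(\partial D_i)\,dt ,
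\]
so $\phi_H^1$ is good. This applies to Dehn twists of either sign around a single disc. By Moser's argument it also applies to every map which is isotopic to the identity with compact support in the interior of $\Sigma$. Hence being good depends only on the mapping class in $\Sigma$.

Next, let $U\subset B$ be a disc with polar coordinates which contains $q$ of the $D_i$ and misses the others. Let $t_U$ be a twist supported in $U$, with $-1\le h'\le0$, such that $h'=-1$ on a set $\{a\le a_0\}$ containing these $q$ discs in its interior. This is a positive Dehn twist, and
\begin{equation}\label{eq:Ptwist}
P(t_U)=\lambda\,\frac{q(q-1)}2+q\big(h(0)-q\lambda\big).
\end{equation}
If $q=2$, we can choose $U$ in its isotopy class with $|U|<2\lambda+\eps$, and choose the coordinates so that one of the two discs is $\{a\le\lambda\}$. Then
\[
\sum_i\min_{\partial D_i}h\ge h(0)-\lambda\ge 2h(0)-3\lambda-\eps=P(t_U)-\eps .
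\]
So positive Dehn twists around two discs are good. If $q=m$, then \eqref{eq:twist} and \eqref{eq:Ptwist} give $Z(t_U)=P(t_U)$. Fix such a twist $t$, with $\{a\le a_0\}$ containing the support of $s$, so that $t$ commutes with $s$.

The mapping class group of $\Sigma$ is the product of the pure braid group with the central subgroup generated by the twists around single discs. The pure braid group is generated by positive twists $A_{ij}$ around two discs, and their product in a suitable order is the central full twist \cite[Sec.~9.3]{FM}. It follows that $A_{ij}^{-1}t$ is a product of the other generators and of twists around single discs. Hence $st^p$ is good for large $p$, and
\[
Z(s)+pZ(t)=Z(st^p)\ge P(s)+pP(t).\qedhere
\]
\end{proof}

\section{Tilings and random braids}\label{s:braids}

\subsection{The main estimate}

From now on $B$ is the regular octagon concentric with $\D$ of area $m\lambda$, where $m=\lfloor0.7N\rfloor$. For $N$ larger than an absolute constant, $B$ lies in $\Omega$ and contains a fixed neighborhood of $\overline\D$.

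\begin{defn}
A \emph{tiling} $T$ is given by a finite connected polygonal graph $\Gamma\subset B$ containing $\partial B$, such that each component of $B\setminus\Gamma$ has area $\lambda$. These components are the \emph{cells}.

A \emph{step} is a triple $(T,g,T')$, where $T,T'$ are tilings and $g\in G_{\BV}$, such that in the interior of $B$ the graphs $g(\Gamma)$ and $\Gamma'$ meet in finitely many points, all of which are crossings of open edges. The components of $B\setminus(g(\Gamma)\cup\Gamma')$ are its \emph{faces}. A \emph{chain} is a sequence of steps $(T_{j-1},g_j,T_j)$, $1\le j\le J$, with $T_J=T_0$.
\end{defn}

Cells and faces are open and simply connected, but their boundaries need not be simple curves. For a cell $Q$, put $\tau(Q)=1$ if $Q$ is convex, and otherwise let $\tau(Q)$ be its number of sides. Any two points of $Q$ are joined in $Q$ by a simple arc made of at most $\tau(Q)$ segments. We set
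\[
\tau(T)=\lambda\sum_{Q\text{ not convex}}\tau(Q),\qquad \rho(g,T)=N\sum_{Q\in T}\iint_{Q\times Q}\Theta_g .
\]
Note that $|\rho(g,T)|\le\int_B\Theta_g^*$.

Consider a step and a cell $Q$ of $g(T)$. The set $\Gamma'\cap Q$ is a forest, since a cycle in it would enclose area at least $\lambda$. Let $n(Q)$ be the number of ends of this forest on $\partial Q$. Then $Q$ contains at most $\max(1,n(Q))$ faces. Write the area of the largest of them as $(1-\eps(Q))\lambda$. The \emph{cost} of the step is
\[
W=\lambda\sum_{Q\in g(T)}n(Q)\,\eps(Q).
\]
Each crossing contributes two ends to $\sum_Q n(Q)$.

\begin{prop}\label{p:chain}
For every chain, with costs $W_j$, and all $L_1,\dots,L_J\ge1$,
\begin{multline*}
\Big|Z(g_J\cdots g_1)-N\sum_j\Cal(g_j)+\frac12\sum_j\rho(g_j,T_{j-1})\Big|\\
\le2+C\sum_j\Big(L_jW_j+\tau(T_j)+\int_B(\Theta^*_{g_j}-L_j)_+\Big).
\end{multline*}
\end{prop}

It is important that the defect of $Z$ is paid only once, however long the chain is.

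A \emph{marking} of a step $(T,g,T')$ is a set $X$ consisting of one point in each cell of $T$, such that $g(X)$ has one point in each cell of $T'$. We call the points of $g(X)$ \emph{markers}, and write $F_Q$ for the face containing the marker of $Q\in g(T)$.

Markings $X_1,\dots,X_J$ of the steps of a chain define a closed braid: apply $g_j$ to $X_j$, then move $g_j(X_j)$ to $X_{j+1}$ inside the cells of $T_j$, with $X_{J+1}=X_1$. Let $w$ be the sum, over unordered pairs of strands, of the angles through which they turn. Explicitly, choose a continuous symmetric branch $\arg_j(x,y)$ of the direction of the line $xy$, for $x,y$ in different cells of $T_j$, with $\arg_J=\arg_0$. For markings $X,Y$ of step $j$, put
\[
\Xi_j(X,Y)=\frac12\sum\big(\arg_{j-1}(x,y)+\Theta_{g_j}(x,y)\big)-\frac12\sum\arg_j(x',y').
\]
The first sum is over $(x,y)\in X\times Y$ in different cells of $T_{j-1}$, and the second is over $(x',y')\in g_j(X)\times g_j(Y)$ in different cells of $T_j$. Then $w=\sum_j\Xi_j(X_j,X_j)$.

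The proposition follows from two lemmas. The first compares $Z$ with $w$.

\begin{lem}\label{l:deform}
Given a chain, there are integers $a_F$, indexed by the faces of its steps, such that for all markings
\[
\Big|Z(g_J\cdots g_1)-\lambda w+\sum_Fa_F\big(\lambda 1_F-|F|\big)\Big|\le2+\sum_j\sum_{Q\in g_j(T_{j-1})}n(Q)\big(\lambda-|F_Q|\big).
\]
Here $1_F$ is $1$ if $F$ contains a marker of its step, and $0$ otherwise.
\end{lem}

The second compares two disjoint markings $X,X^*$ of one step $(T,g,T')$. Let $z_Q,z_Q^*$ be their markers in $Q\in g(T)$. We say that $Q$ is \emph{split} if these lie in different faces.

\begin{lem}\label{l:dimer}
With $\Xi$ the function associated to this step,
\begin{multline*}
\lambda\big|\Xi(X,X)+\Xi(X^*,X^*)-2\Xi(X,X^*)\big|\le C\tau(T)+C\tau(T')\\
+C\lambda\sum_{Q\text{ split}}\Big(n(Q)+\Theta_g^*(g^{-1}z_Q)+\Theta_g^*(g^{-1}z_Q^*)\Big).
\end{multline*}
\end{lem}

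We postpone their proofs and first deduce the proposition.

\begin{proof}[Proof of Proposition~\ref{p:chain}]
For each step the matrix $N|Q\cap Q'|$, with $Q\in g(T)$ and $Q'\in T'$, is doubly stochastic. By the Birkhoff--von Neumann theorem it is the expectation of a random permutation matrix. Choose such a permutation, and then a uniformly distributed point in each matched intersection $Q\cap Q'$. This gives a random marking $X_j$ whose marker in any given cell of either tiling is uniformly distributed in that cell.

In particular $\bE(\lambda1_F)=|F|$ and $\bE(\lambda-|F_Q|)\le2\lambda\eps(Q)$. By Lemma~\ref{l:deform},
\[
\Big|Z(g_J\cdots g_1)-\lambda\sum_j\bE\,\Xi_j(X_j,X_j)\Big|\le2+2\sum_jW_j .
\]
Let $X_j^*$ be an independent copy of $X_j$. In $\sum_j\bE\,\Xi_j(X_j,X_j^*)$ the integrals of the bounded functions $\arg_j$ cancel. What remains are the integrals of $\Theta_{g_j}$ over pairs of points in different cells, so
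\[
\lambda\sum_j\bE\,\Xi_j(X_j,X_j^*)=\sum_j\Big(N\Cal(g_j)-\frac12\rho(g_j,T_{j-1})\Big).
\]
The difference $\lambda\bE\,\Xi_j(X_j,X_j)-\lambda\bE\,\Xi_j(X_j,X_j^*)$ is bounded by taking expectations in Lemma~\ref{l:dimer}. A cell $Q$ is split with probability at most $2\eps(Q)$, and $n(Q)\ge1$ if it is split. The inequality $\Theta^*_{g_j}\le L_j+(\Theta^*_{g_j}-L_j)_+$ now gives the result.
\end{proof}

\subsection{Deforming to a permutation of discs}

We now prove Lemma~\ref{l:deform}. We begin by putting coordinates on the cells.

\begin{lem}\label{l:liouville}
The cells of a tiling admit polar coordinates, with $0\le a<\lambda$, such that the forms $(\lambda-a)\,d\vartheta$ extend to a smooth $1$-form $\beta$ on the complement of the centers in $B$, whose restriction to every edge is zero. For finitely many tilings, these forms can be taken to agree near $\partial B$.
\end{lem}

\begin{proof}
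We first define a vector field $Y$ of divergence $-1$ near $\Gamma$. Near a vertex $v$, let $Y(x)=-\frac12(x-v)$. Along an edge $[0,l]\times\{0\}$, in orthonormal coordinates, let
\[
Y=h(x)\partial_x-(1+h'(x))\,y\,\partial_y,
\]
where $h'\ge-\frac12$, $h=-x/2$ near $0$, and $h=-(x-l)/2$ near $l$. Given finitely many tilings, we use a common set of vertices and a common field along $\partial B$. The form $\beta=\iota_Y\omega$ vanishes on the edges and satisfies $d\beta=-\omega$.

Near $\Gamma$ the field $Y$ strictly decreases the distance to $\Gamma$. So each cell $Q$ contains a smooth circle near $\partial Q$, transverse to $Y$, whose forward flow fills the annulus between the circle and $\partial Q$. If the circle encloses area $a_0$, then $\beta$ is a nowhere zero form on it with integral $\lambda-a_0$. Write this form as $(\lambda-a_0)\,d\vartheta$. Extend $\vartheta$ to be constant along the flow, and put $\lambda-a=e^{-s}(\lambda-a_0)$ at flow time $s$. Then $\beta=(\lambda-a)\,d\vartheta$ on the annulus. By Moser's theorem these coordinates extend to polar coordinates on $Q$, and we extend $\beta$ by the same formula.
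\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:deform}]
We assume until Step 5 that the $g_j$ are smooth. Put $\Psi=g_J\cdots g_1$.

\medskip
\noindent{\bf Step 1: an isotopy associated to two forms.}
Let $\beta,\beta'$ be primitives of $-\omega$ on the complement of a finite set of markers in $B$. Suppose that they agree near $\partial B$ and restrict to zero on it, and that near each marker both equal $(\lambda-a)\,d\vartheta$ in the same polar coordinates. Then $\beta'-\beta=du$, where $u$ vanishes near $\partial B$ and is constant near each marker.

Let $\jmath_s$, $s\ge0$, be the flow of the field $Y$ defined by $\iota_Y\omega=\beta$. Near a marker $Y=(\lambda-a)\partial_a$, and everywhere $\jmath_s^*\beta=e^{-s}\beta$. The complement of the image of $\jmath_s$ consists of one closed disc $K_s$ of area $(1-e^{-s})\lambda$ around each marker, and the flow extends the polar coordinates over it. Define $\jmath'_s$ and $K'_s$ from $\beta'$ in the same way.

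Let $e_s$ be $\jmath_s'\circ\jmath_s^{-1}$ outside the discs $K_s$, and the identity in polar coordinates from $K_s$ to $K_s'$. The two formulas agree near $\partial K_s$. So $e_s$ is an area-preserving isotopy, supported in the interior of $B$ and fixing the markers. Outside the $K'_s$ its velocity is $\omega$-dual to
\[
\beta'-(e_s)_*\beta=e^{-s}(\jmath'_s)_*(\beta'-\beta),
\]
so its Hamiltonian there is $e^{-s}u\circ(\jmath'_s)^{-1}$.

Fix a large $S$. For $0\le s<S$, the values of this Hamiltonian on the moving circle $e_s(\partial K_S)$ are the values of $e^{-s}u$ on $\partial K_{S-s}$. We can also exchange $\beta$ and $\beta'$ and run the resulting isotopy backwards. This gives a second isotopy from the identity to $e_S$. It also moves $\partial K_S$ to $\partial K'_S$, and its Hamiltonian takes on the moving circle the values of $e^{-s}u$ on $\partial K'_{S-s}$. We refer to these as the \emph{first} and \emph{second} isotopy.

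Finally, if $p$ is a marker and $z$ lies outside the discs $K_S$, then
\begin{equation}\label{eq:gap}
\Theta_{e_S}(p,z)=O(S)\quad\text{as }S\to\infty,
\end{equation}
uniformly in $z$. Indeed, in the complement of the markers, the path $e_s(z)$ is homotopic to a backward trajectory of $Y$ followed by a forward trajectory of $Y'$, each of duration $S$. A trajectory leaves a small coordinate disc around $p$ radially, and outside this disc its angular velocity around $p$ is bounded.

\medskip
\noindent{\bf Step 2: the forms associated to a step.}
Choose forms $\beta_j$ for the $T_j$ by Lemma~\ref{l:liouville}, with $\beta_J=\beta_0$. Consider step $j$, and write it as $(T,g,T')$. Choose area-preserving diffeomorphisms $\kappa$ and $\kappa'$, with compact support in the cells of $T$ and of $T'$ respectively, with the following properties: $\kappa$ takes the centers to $X_j$; $\kappa'$ takes $g(X_j)$ to the centers; and $\kappa'g\kappa$ is the identity in polar coordinates near each center. Step 1 applies to
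\[
\beta=(g\kappa)_*\beta_{j-1},\qquad\beta'=(\kappa')^*\beta_j .
\]
Write $\beta'-\beta=du_0$.

Let $\gamma\subset\Gamma'$ be a crosscut of a cell $Q\in g(T)$, and let $V\subset Q$ be one of its sides. Since $\beta'$ vanishes on $\gamma$ and $\beta$ vanishes on $\partial Q$, Stokes' theorem gives
\begin{equation}\label{eq:flux}
\int_\gamma du_0=\pm\sum_{F\subset V}\big(\lambda1_F-|F|\big).
\end{equation}
Taking for $V$ the side without the marker, we see that this is at most $\lambda-|F_Q|$ in absolute value. So, for each tree of the forest $\Gamma'\cap Q$, the values of $u_0$ at its ends lie in an interval of length $\lambda-|F_Q|$.

Choose a smooth function $v$, with compact support in the cells of $g(T)$ and away from the markers, such that on each tree the function $u=u_0-v$ takes values in an arbitrarily small neighborhood of this interval. A tree is adjacent to at most as many cells of $T'$ as it has ends. Also each $\partial Q'$ is connected, and $u=0$ on $\partial B$. Hence, for any given $\eta>0$, we can arrange that
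\begin{equation}\label{eq:osc}
\sum_{Q'\in T'}\osc_{\partial Q'}u\le\sum_{Q\in g(T)}n(Q)\big(\lambda-|F_Q|\big)+\eta .
\end{equation}
For each $Q'\in T'$ fix a point $q(Q')\in\partial Q'\cap g(\Gamma)$ and a simple path in $\Gamma'$ from $\partial B$ to this point. Decomposing the paths into crosscuts and using \eqref{eq:flux}, we get
\begin{equation}\label{eq:aF}
\sum_{Q'}u(q(Q'))=\sum_Fa_F\big(\lambda1_F-|F|\big),
\end{equation}
where $F$ runs over the faces of this step. The integers $a_F$ depend only on the combinatorics of $g(\Gamma)\cup\Gamma'$ and of the chosen paths.

\medskip
\noindent{\bf Step 3: moving the discs.}
Let $\mathcal K_j$ be the family of discs $\{a\le(1-e^{-S})\lambda\}$ in the cells of $T_j$. For large $S$, the maps $\kappa$ and $\kappa'$ are generated by Hamiltonians supported in the interiors of $\mathcal K_{j-1}$ and $\mathcal K_j$. The discs $K_S$ of $\beta$ and of $\beta'$ are then $g(\mathcal K_{j-1})$ and $\mathcal K_j$. Perform the following four isotopies in succession:
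\begin{enumerate}[(i)]
\item the isotopy to $g\kappa g^{-1}$;
\item the first isotopy for the pair $(\beta,\beta+dv)$;
\item the second isotopy for the pair $(\beta+dv,\beta')$;
\item the isotopy to $\kappa'$.
\end{enumerate}
Call the resulting map $E_j$. By construction, $E_jg_j$ maps $\mathcal K_{j-1}$ to $\mathcal K_j$ and is the identity in polar coordinates near each disc.

Consider the Hamiltonians on the boundary of a moving disc. In (i) and (iv) they vanish. The discs $K_\sigma$ of $\beta$ exhaust the cells of $g(T)$ as $\sigma\to\infty$, and $v$ has compact support in these cells. So in (ii) the time integrals of the maximum and of the minimum tend to $0$ as $S\to\infty$. The discs $K'_\sigma$ exhaust the cells of $T'$. So in (iii) both integrals lie within $o(1)$ of the interval $u(\partial Q')$, where $Q'$ is the cell in which the disc arrives.

\medskip
\noindent{\bf Step 4: conclusion for smooth maps.}
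The map $s=E_Jg_J\cdots E_1g_1$ permutes the discs $\mathcal K_0$, and a power of it is the identity near them. We deform $\Psi$ to $s$ by inserting $E_1,\dots,E_J$ in this order. While $E_j$ is being inserted, the image of $\mathcal K_0$ is the image under $g_J\cdots g_{j+1}$ of the moving discs of Step 3. This gives an isotopy from the identity to $s\Psi^{-1}$ whose Hamiltonian on the moving circles is as described there.

Conjugate everything by the dilation which gives the discs area $\lambda$. This dilation tends to the identity as $S\to\infty$, so it changes $Z(\Psi)$ and the above integrals by $o(1)$. For large $S$ the dilated octagon has area less than $(m+1)\lambda$. The moving circles are then part of a monotone link whose other components lie outside the octagon. Lagrangian control, together with \eqref{eq:osc} and \eqref{eq:aF}, gives
\[
\Big|Z(s\Psi^{-1})-\sum_Fa_F(\lambda1_F-|F|)\Big|\le\sum_j\sum_Qn(Q)\big(\lambda-|F_Q|\big)+J\eta+o(1).
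\]

By Proposition~\ref{p:perm}, $Z(s)=P(s)$. Under the factors of $s$, the centers move inside cells to $X_j$, are carried by $g_j$, stay fixed during (ii) and (iii), and move inside cells back to the centers. So the first term of $P(s)$ is $\lambda w$. The complement of the discs has area $O(e^{-S})$, so by \eqref{eq:cocycle} and \eqref{eq:gap} the second term is $O(Se^{-S})$. Since
\[
|Z(s)-Z(s\Psi^{-1})-Z(\Psi)|\le2,
\]
the inequality of the lemma follows on letting $S\to\infty$ and then $\eta\to0$.

\medskip
\noindent{\bf Step 5: homeomorphisms.}
Let $(T,g,T')$ be any step. We claim that $g$ is a uniform limit of diffeomorphisms $\psi\in G$ for which $\psi(\Gamma)\cup\Gamma'$ has the same combinatorics as $g(\Gamma)\cup\Gamma'$.

Around each crossing in $\D$, choose a small Jordan disc $\Delta$ with boundary of measure zero, which meets each of the two graphs in a single crosscut. Replace the crosscut of $g(\Gamma)$ by one of measure zero which has the same endpoints, cuts off the same areas, crosses $\Gamma'$ once, and is straight near the crossing. By the theorems of Schoenflies and Oxtoby--Ulam we can redefine $g$ on $g^{-1}(\Delta)$, preserving area, so that it takes the edge of $\Gamma$ to the new crosscut and is affine near the preimage of the crossing.

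Now approximate the new map by area-preserving diffeomorphisms which agree with it on fixed neighborhoods of these finitely many points. This is possible by the smoothing theorem, after composing with the inverse of a diffeomorphism having the same germs there. Away from these neighborhoods and from $\partial B$, the image of $\Gamma$ is at positive distance from $\Gamma'$, so no new intersections appear. This proves the claim.

As $\psi\to g$, the boundaries of corresponding faces converge as parametrized curves, and their limits have measure zero. So the areas of the faces converge, and each point of a face eventually lies in the corresponding face. A marking for $g$ is therefore eventually a marking for $\psi$. The integers $n(Q)$ and $a_F$ are unchanged, while $w$ and $Z$ converge. Hence the inequality passes to the limit.
\end{proof}

\subsection{Comparing two markings}

\begin{proof}[Proof of Lemma~\ref{l:dimer}]
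In each cell $Q$ of either $g(T)$ or $T'$, choose a simple arc $\alpha_Q$ from its marker $z_Q^*$ to its marker $z_Q$. For $Q\in g(T)$ we require that it pass through each face at most once. For $Q'\in T'$ we require that it consist of at most $\tau(Q')$ segments. Write $\langle\alpha,z\rangle$ for the variation of $\arg(\cdot-z)$ along $\alpha$, and set
\[
\mathcal D(T')=\sum_{Q_1\ne Q_2\in T'}\big(\langle\alpha_{Q_1},z_{Q_2}\rangle-\langle\alpha_{Q_1},z^*_{Q_2}\rangle\big).
\]
Define $\mathcal D(g(T))$ in the same way. From the definition of $\Xi$,
\[
\Xi(X,X)+\Xi(X^*,X^*)-2\Xi(X,X^*)=\tfrac12\big(\mathcal D(g(T))-\mathcal D(T')\big).
\]
Note that $c=\sum_{Q\in g(T)}\alpha_Q-\sum_{Q'\in T'}\alpha_{Q'}$ is a $1$-cycle.

Fix $Q'\in T'$, with markers $z$ and $z^*$, and let $Q_1\ni z$ and $Q_2\ni z^*$ be the cells of $g(T)$ containing them. Let $c_0$ be obtained from $c$ by deleting the arcs of $Q_1$, $Q_2$ and $Q'$. The terms of $\mathcal D(g(T))-\mathcal D(T')$ in which angles are measured from $z$ or $z^*$ add up to
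\[
\langle c_0,z\rangle-\langle c_0,z^*\rangle,
\]
plus, in the case $Q_1\neq Q_2$, the quantity $\langle\alpha_{Q_2},z\rangle-\langle\alpha_{Q_1},z^*\rangle$.

Outside $Q'$, the function $\arg(\cdot-z)-\arg(\cdot-z^*)$ has a continuous branch bounded by $\tau(Q')/2$, namely the angle subtended by $\alpha_{Q'}$. The chain $c_0$ meets $Q'$ in some number $p(Q')$ of simple crosscuts. Each has intersection number $0$ or $\pm1$ with $\alpha_{Q'}$. If $Q_1=Q_2$ then $c_0$ is a cycle, and the total above is at most $p(Q')$ in absolute value.

If $Q_1\ne Q_2$, then the boundary of $c_0$ is a difference of two points outside $Q'$, so
\[
|\langle c_0,z\rangle-\langle c_0,z^*\rangle|\le p(Q')+\tau(Q').
\]
The number $\langle\alpha_{Q_2},z\rangle$ does not depend on the choice of arc in $Q_2$. Computing it with the image under $g$ of a polygonal arc gives
\[
|\langle\alpha_{Q_2},z\rangle|\le\tfrac12\tau(g^{-1}Q_2)+2\Theta^*_g(g^{-1}z),
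\]
and similarly for $\langle\alpha_{Q_1},z^*\rangle$. In this case both $Q_1$ and $Q_2$ are split.

Now sum over $Q'$. Each cell of $g(T)$ occurs once as $Q_1$ and once as $Q_2$. Only arcs of split cells give crosscuts, so $\sum_{Q'}p(Q')\le\sum_{Q\text{ split}}n(Q)$. The terms $\tau=1$ coming from convex cells are absorbed because $n(Q)\ge1$ for split cells.
\end{proof}

\section{The subleading asymptotics and the Ruelle invariant}\label{s:weyl}

In this section we prove Theorem~\ref{t:main} by applying Proposition~\ref{p:chain} to suitable random tilings.

\subsection{Constructing tilings}

The following lemma uses a standard way of ordering triangles in a strip; compare \cite{AHMS}.

\begin{lem}\label{l:cut}
Let $R$ be a polygonal region with connected interior, whose area is a multiple of $\lambda$, triangulated by triangles of area at most $\lambda$. Then $R$ can be cut into simply connected open cells of area $\lambda$, using edges of the barycentric subdivision and at most one further segment in each triangle of that subdivision.
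\end{lem}

\begin{proof}
Draw a spanning tree of the dual graph through barycenters and midpoints of edges. Walking around this tree lists all the small triangles, so that consecutive ones share an edge. Follow this strip, sweeping out each triangle by the segments from the common vertex of its entry and exit edges. Cut whenever the area swept is a multiple of $\lambda$.
\end{proof}

A \emph{frame} is an area- and orientation-preserving affine map $A$. Its \emph{lattice cells} are the images under $A$ of the squares of the grid $r\bZ^2$. Let $S$ be $B$ or a square, with area a multiple of $\lambda$. To \emph{tile $S$ with frame $A$}, keep the lattice cells whose closures lie in the interior of $S$. In each row these form an interval, so the rest of $S$ is connected. Triangulate its intersections with the other lattice cells and apply Lemma~\ref{l:cut}. If the linear part of $A$ has norm at most $K$, the new cells lie within $C_Kr$ of $\partial S$, and
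\begin{equation}\label{eq:tame}
\text{every disc of radius $r$ meets at most $C_K$ edges.}
\end{equation}

Near $\partial B$ all our maps are the identity. There we put the graphs of different tilings in general position by a small perturbation, replacing edges by broken lines with a bounded number of segments and keeping the areas. Elsewhere general position will hold almost surely, by \eqref{eq:count} and the remark following it.

\subsection{$O(1)$ subleading asymptotics}

\begin{proof}[Proof of Theorem~\ref{t:main}(1)]
Let $T,T'$ be tilings of $B$ whose frames are translations by independent vectors, uniformly distributed in $[0,r]^2$. For $k\ge k_0$ they are square grids on a neighborhood of $\overline\D$. Consider the chain $(T,\varphi,T')$, $(T',\id,T)$.

By \eqref{eq:count}, the expected number of crossings in $\D$ for the first step is at most $CN\|D\varphi\|$. By \eqref{eq:tame}, all other contributions to $\sum n(Q)$ in the two steps total at most $CN$, and $\tau(T),\tau(T')\le C$. So for some choice of the vectors, $W_1+W_2\le C\|D\varphi\|$. Now apply Proposition~\ref{p:chain} with $L_1=L_2=1$, and use Theorem~\ref{t:max} to bound $\rho(\varphi,T)$ and the integral of $\Theta^*_\varphi$.
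\end{proof}

\subsection{The second term}

\begin{prop}\label{p:n}
There is an absolute constant $C$ such that, for all $\varphi\in G_{\BV}$ and $n\ge1$,
\[
\limsup_{N\to\infty}\Big|nZ(\varphi)-nN\Cal(\varphi)+\frac12\int_\D\theta_n\Big|\le C.
\]
\end{prop}

Dividing by $n$ and letting $n\to\infty$ gives $Z(\varphi)-N\Cal(\varphi)\to-\frac12\Ru(\varphi)$. This is \eqref{eq:twoterm}, so the proposition completes the proof of Theorem~\ref{t:main}.

\begin{proof}
Fix $n$, and choose $L\ge1$ with $n\int(\Theta_\varphi^*-L)_+\le1$. Let $\eps>0$.

\medskip
\noindent{\bf Step 1: a regular set and a singular set.}
A matrix $\nu$ of rank one has the form $R_1\operatorname{diag}(\sigma,0)R_2$, with $R_1,R_2$ rotations. So there are $A^\pm\in\mathrm{SL}(2,\R)$ making $(A^+)^{-1}\nu A^-$ arbitrarily small. By the theorems of Alberti, Lusin and Egorov, we can find a compact set $\Lambda\subset\D$ of area zero and a compact set $E\subset\Omega$ with the following properties, where $E_j=\varphi^j(E)$ and $0\le j<n$.
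\begin{enumerate}[(i)]
\item There are continuous maps $A^\pm:\Lambda\to\mathrm{SL}(2,\R)$ with $\|(A^+)^{-1}\nu A^-\|<\eps$ on $\Lambda$.
\item $\varphi$ is uniformly differentiable at the points of $E_j$, and $\nabla\varphi$ is continuous on $E_j$.
\item $E_j\cap\Lambda=\emptyset$ and $|D^s\varphi|(E_j)=0$.
\item $|\Omega\setminus E|<\eps$ and $|D\varphi|(\Omega\setminus(\Lambda\cup E_j))<\eps$.
\end{enumerate}
Let $K$ bound the norms of $A^\pm$ on $\Lambda$ and of $\nabla\varphi^j$ on $E$ for $j\le n$.

We introduce a small $\delta>0$ and a large integer $M$. Constants $C_K$ may depend on all the choices made before $\delta$ and $M$. Constants $C_{K,\delta}$ may also depend on $\delta$. The symbol $o(1)$ refers to $N\to\infty$ with everything else fixed. We call a quantity \emph{negligible} if it is bounded by
\[
C_K\delta+C_{K,\delta}/M+o(1).
\]

\medskip
\noindent{\bf Step 2: the tilings.}
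We use two grids. The squares of the grid $M^2r\bZ^2$ are called \emph{blocks}. The squares of a second grid, of mesh $Mr$, are called \emph{patches}. Let $\mathcal C$ be the $C_Kr$-neighborhood in $\Omega$ of the boundaries of the patches. We take the constant large enough that $\mathcal C$ contains the non-lattice cells of the patches below, together with their neighbors. Averaging over the position of the second grid, we may assume that
\begin{equation}\label{eq:collar}
|D\varphi|(\mathcal C\cup\varphi^{-1}\mathcal C)\le C_K/M .
\end{equation}

For each block $U$ meeting $E$, choose $x_U\in E\cap U$, and let $A_{j,U}$ be the affine map tangent to $\varphi^j$ at $x_U$. By (ii), uniformly in $U$ and for $j\le n$,
\begin{equation}\label{eq:affine}
\varphi^j=A_{j,U}+o(r)\quad\text{on }U .
\end{equation}
A patch is \emph{regular at time $j$} if it is contained in $\varphi^j(U)$ for such a block. Its frame at time $j$ is then $A_{j,U}$. The frame at time $j$ of any other patch is the translation by a vector $w_j$, uniformly distributed in $[0,r]^2$.

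We make two modifications of these frames.
\begin{itemize}
\item \emph{Outgoing frames}, for $0\le j<n$. On each patch $S$ meeting $\Lambda$, use instead a frame with linear part $A^-(x)$, for some $x\in\Lambda\cap S$.
\item \emph{Incoming frames}, for $0<j\le n$. On each patch $S$ meeting $\varphi(\Lambda)$, use instead a frame with linear part $A^+(x)$, for some $x\in\Lambda\cap\varphi^{-1}(S)$.
\end{itemize}
The translation part of each modified frame is uniformly distributed modulo its lattice. The modified patches have total area $o(1)$.

Given frames on the patches, we form a tiling as follows. Tile each patch lying in $B$ at distance more than $r$ from $\partial B$ with its frame. Translate all these cells by one vector, uniformly distributed in the disc of radius $\delta r$. Then cut up the rest of $B$ by Lemma~\ref{l:cut}, using a triangulation subordinate to a square grid of mesh $r$. In this way we obtain tilings $T_j^{\out}$ and $T_j^{\inn}$. All the random vectors are independent.

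These tilings satisfy \eqref{eq:tame}, and $\tau$ is negligible for each of them. The region within $CMr$ of $\partial B$ contributes $o(1)$ to every cost, and we ignore it from now on. Our chain will be
\[
T_0^{\out}\xrightarrow{\varphi}T_1^{\inn}\xrightarrow{\id}T_1^{\out}\xrightarrow{\varphi}\cdots\xrightarrow{\varphi}T_n^{\inn}\xrightarrow{\id}T'\xrightarrow{b}T''\xrightarrow{\id}T_0^{\out},
\]
where $T'$, $T''$ and $b$ are defined in Step 4.

The steps $(T_j^{\inn},\id,T_j^{\out})$ have negligible cost. Indeed, away from $\mathcal C$ and the modified patches, the two tilings differ by a translation of length at most $2\delta r$, so that $\eps(Q)\le C_K\delta$. By \eqref{eq:tame}, the number of crossings in any disc of radius $r$ is at most $C_K$.

\medskip
\noindent{\bf Step 3: the cost of $(T_j^{\out},\varphi,T_{j+1}^{\inn})$.}
For a Borel set $V$, let $\chi(V)$ be $\lambda$ times the expected number of crossings in $\varphi(V)$. Formula \eqref{eq:count} gives two estimates.

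The final translations give the offset of each edge a density at most $C/(\delta r)$. Together with \eqref{eq:tame}, this yields
\begin{equation}\label{eq:crude}
\chi(V)\le C_{K,\delta}|D\varphi|(V).
\end{equation}
Next, suppose that $V$ and $\varphi(V)$ each lie in a single patch and miss $\mathcal C$. Suppose also that the two frames have linear parts $A,A'$ and independent, uniformly distributed translation parts. Applying \eqref{eq:count} to the coordinate functions of the frames gives
\begin{equation}\label{eq:fine}
\chi(V)\le C\int_V\|(A')^{-1}\nu A\|\,d|D\varphi| .
\end{equation}

By \eqref{eq:collar} and \eqref{eq:crude}, the set $\mathcal C\cup\varphi^{-1}\mathcal C$ contributes negligibly. We divide its complement into three parts.

On $\Lambda$, property (i) and \eqref{eq:fine} bound $\chi$ by $C\eps\|D\varphi\|+o(1)$.

If $x\notin\Lambda\cup E_j$, then for large $N$ the patches of $x$ and $\varphi(x)$ are neither regular nor modified, so \eqref{eq:fine} applies with $A=A'=\id$. The set of such $x$ for which this is not yet the case has $|D\varphi|$-measure $o(1)$. By (iv) and \eqref{eq:crude}, the contribution of this part is at most $C\eps+o(1)$.

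It remains to treat $E_j$. Let $E^\circ$ consist of the points $x\in E\cap B$ at distance at least $C_KMr$ from $\partial B$ and from the boundaries of the blocks, such that $x,\varphi(x),\dots,\varphi^n(x)\notin\mathcal C$. Then $|(E\cap B)\setminus E^\circ|\le C_K/M+o(1)$. On $E_j$ we have $|D\varphi|\le C_K\,dx$, so by \eqref{eq:crude} we may discard the complement of $\varphi^j(E^\circ)$.

Let $x\in\varphi^j(E^\circ\cap U)$. By \eqref{eq:affine} and (iii), for large $N$ the patches of $x$ and $\varphi(x)$ have frames $A_{j,U}$ and $A_{j+1,U}$. In the coordinates of these frames, $\varphi=\id+o(r)$ near $x$ and $\nabla\varphi(x)=\id+o(1)$. In particular, if $\varphi(x)$ is a crossing, the cells adjacent to it have $\eps(Q)\le C_K\delta+o(1)$. We count these crossings by \eqref{eq:count}.

For edges which are parallel in these coordinates, the relevant entry of $\nabla\varphi$ is $o(1)$, so they contribute $o(1)$ to $\chi$. For perpendicular edges, $x$ must lie within $C_K\delta r$ of a vertex of the untranslated lattice. Such points have total area at most $C_K\delta^2$, and the two offsets have densities at most $C_K/(\delta r)$. So these edges contribute at most $C_K$. Altogether, $\varphi^j(E^\circ)$ contributes at most $C_K\delta+o(1)$ to the expected cost.

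We conclude that the expected cost of the step is at most $C\eps\|D\varphi\|$ plus a negligible term. All the other costs in the chain will be bounded almost surely. So we can fix the random vectors in such a way that the $n$ steps involving $\varphi$ have total cost at most $Cn\eps\|D\varphi\|$ plus a negligible term.

\medskip
\noindent{\bf Step 4: closing the chain.}
The cells at time $n$ may be very thin, and we must return to squares at a cost independent of $K$.

On a patch which is regular at time $n$, write the linear part of the frame as $R_1\operatorname{diag}(\sigma,1/\sigma)R_2$, with $\sigma\ge1$ and $R_1,R_2$ rotations, and let $t=\lfloor\sigma\rfloor$. On this patch use the linear frame $R_1\operatorname{diag}(t,1/t)$ for $T'$, and the linear frame $R_1$ for $T''$. On the other patches use the identity for both. Form $T'$ and $T''$ as in Step 2.

In the steps $(T_n^{\inn},\id,T')$ and $(T'',\id,T_0^{\out})$, the linear parts $A,A'$ of the two frames on an unmodified patch satisfy $\|(A')^{-1}A\|\le2$. So $n(Q)\le C$ away from $\mathcal C$ and the modified patches. Each of these two steps therefore costs at most $C$ plus a negligible term.

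In a patch with $t\ge2$, consider the images under $R_1$ of the rectangles of the grid $tr\bZ\times r\bZ$. We call those lying in the interior of the patch \emph{boxes}. Identify a box affinely with $[-1,1]^2$. Before the final translations, $T'$ divides it into $t$ horizontal strips and $T''$ divides it into $t$ vertical strips.

Let $b$ move each square curve $\{\|x\|_\infty=\varrho\}$ counterclockwise along itself by the distance $d(\varrho)$. Here $d(\varrho)=2\varrho$ for $\varrho\le1-\delta$, and $d$ then decreases linearly to $d(1)=0$. Outside the boxes, let $b$ be the identity. The map $b$ preserves area and is piecewise linear, with a bounded number of pieces in each box. It is the quarter turn on $\{\varrho\le1-\delta\}$. Hence $(T',b,T'')$ has negligible cost. The boxes lie within $o(1)$ of the support of $\varphi$, so $b\in G_{\BV}$ for large $N$.

We have $\Theta_b^*\le1$. Indeed, consider the isotopy which scales the distance $d$. Two points which are not in the same box remain separated by a line. Of two points in the same box, the outer one visits at most two adjacent sides of its square, so their difference stays in a union of two half-planes which omits a quadrant.

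On each box, $b$ is conjugate in $G$ to a twist whose profile $h$ is $C^1$, with $-\frac14\le h'\le0$. Apply \eqref{eq:twist} to this fixed map with an arbitrary value of $k$, and let that value tend to infinity. By Theorem~\ref{t:main}(1), we find that $\Cal(b)$ is the sum of the integrals $\int h$. Returning to our value of $N$, monotonicity of $h$ gives
\begin{equation}\label{eq:b}
|Z(b)-N\Cal(b)|\le\sum_{\text{boxes}}h(0)\le\tfrac14 .
\end{equation}

We now apply Proposition~\ref{p:chain}, with $L_j=L$ for the steps involving $\varphi$ and $L_j=1$ for the others. Using \eqref{eq:b} and $|Z(b\varphi^n)-Z(b)-nZ(\varphi)|\le2$, we obtain, up to a negligible term,
\begin{equation}\label{eq:almost}
\Big|nZ(\varphi)-nN\Cal(\varphi)+\frac12\sum_{j=0}^{n-1}\rho(\varphi,T_j^{\out})\Big|\le C+CnL\eps\|D\varphi\| .
\end{equation}

\medskip
\noindent{\bf Step 5: identifying the rotation.}
Give $B\times B$ the measure $N\,dx\,dz$, and let $\Pi_j$ be the set of pairs lying in a common cell of $T_j^{\out}$. The first projection takes the measure on $\Pi_j$ to the area measure on $B$, and $\rho(\varphi,T_j^{\out})=\int_{\Pi_j}\Theta_\varphi$.

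Let $\Pi$ be the set of pairs $(x,z)$ with $x\in E^\circ$ which lie in a common square of $r\bZ^2$, both points being at distance at least $C_K\delta r$ from its boundary. Its measure is at least $|B|-\eps$, up to a negligible term. By \eqref{eq:affine}, $(\varphi^j\times\varphi^j)(\Pi)\subset\Pi_j$ for $j<n$. On the remaining part of $\Pi_j$ we use
\[
|\Theta_\varphi(x,z)|\le L+(\Theta^*_\varphi(x)-L)_+ .
\]
By \eqref{eq:cocycle} and the choice of $L$, we get, up to a negligible term,
\[
\Big|\sum_{j=0}^{n-1}\rho(\varphi,T_j^{\out})-\int_\Pi\Theta_{\varphi^n}\Big|\le nL\eps+1 .
\]
By (ii), $|\Theta_{\varphi^n}(x,z)-\theta_n(x)|\le1$ on $\Pi$ for large $N$. By \eqref{eq:theta}, the integral of $\theta_n(x)$ over $\Pi$ differs from $\int_\D\theta_n$ by at most $nL\eps+1$ plus a negligible term.

So in \eqref{eq:almost} we may replace the sum by $\int_\D\theta_n$. Now let $N\to\infty$, then $M\to\infty$, then $\delta\to0$, and finally $\eps\to0$. Since $L$ does not depend on $\eps$, the proposition follows.
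\end{proof}

\section{Maps with many small twists}\label{s:sharp}

We end with the examples which show that Theorem~\ref{t:main} is sharp.

\begin{proof}[Proof of Theorem~\ref{t:sharp}]
Fix a smooth non-increasing function $h$ on $[0,\infty)$, supported in $[0,1)$, with $h(0)=1$. Put
\[
q(x)=x\int_0^1h-\sum_{i\ge1}h(i/x).
\]
Then $0\le q\le1$. Moreover $q(x)\to0$ as $x\to0$, and $q(x)\to\frac12$ as $x\to\infty$.

On a round disc of area $\alpha$, the \emph{twist of strength $\sigma$} is the one generated by $\sigma\alpha\,h(a/\alpha)$. Its derivative and that of its inverse are within $O(\sigma)$ of the identity, and its Ruelle invariant is $\sigma\alpha$. By \eqref{eq:twist}, it satisfies $Z-N\Cal=-\sigma\alpha\,q(N\alpha)$. Fixing $\alpha$ and letting $\sigma\to\infty$ proves the third item.

Let $0<b_j\le c\,2^{-j}$, with $c$ small. Choose disjoint squares in $\D$ of areas $2b_j$ which converge to an interior point. In the $j$-th square place finitely many disjoint round discs of equal area $\alpha_j$ and total area $b_j$. The number $\alpha_j$ can be taken as small as we like. Let $\varphi$ be the twist of strength $\sigma_j$ on each of these discs, and the identity elsewhere. It is smooth away from one point. If $\sigma_j\alpha_j\to0$, then the Hamiltonians and the flows of the finite truncations converge uniformly. So $\varphi$ is a hameomorphism, and
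\begin{equation}\label{eq:example}
Z(\varphi)-N\Cal(\varphi)=-\sum_j\sigma_jb_j\,q(N\alpha_j).
\end{equation}

For the first item, choose $\sigma_j\ge2^j$ so large that $\Phi(\|\nabla\varphi\|)\le2^{-j}\sigma_j$ on twists of strength $\sigma_j$, and let $b_j=c/\sigma_j$. Then $\Phi(\|\nabla\varphi\|)$ is integrable. Choose $\alpha_j$ so small that $\sigma_j\alpha_j\to0$, and that $\sigma_jt\le\varpi(t)$ for all $t$ up to the diameter of the discs. Since $\varphi$ fixes the boundaries of the discs, $\varphi^{\pm1}$ have modulus of continuity $O(\varpi)$. Each term of the sum in \eqref{eq:example} is non-negative and tends to $c/2$ as $N\to\infty$. So the left hand side tends to $-\infty$.

For the second item, take $b_j=c\,2^{-j}$ and $\sigma_j=5^{-j}$. Then $\varphi$ is a $C^1$ diffeomorphism, and the remainder in \eqref{eq:twoterm} is
\[
c\sum_i10^{-i}\big(\tfrac12-q(N\alpha_i)\big).
\]
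Suppose that $\alpha_1,\dots,\alpha_{j-1}$ have been chosen. Choose $N_j=k_j+1$, larger than its predecessors, so that $j\eps_{k_j}\le10^{-j}$ and so that for $N=N_j$ the terms of the sum with $i<j$ total at most $10^{-j}/20$ in absolute value. Then choose $\alpha_j$ with $q(N_j\alpha_j)\le\frac1{10}$. The terms with $i>j$ total at most $10^{-j}/18$ in absolute value. So the remainder at $k_j$ is at least $c\,10^{-j}/4\ge cj\eps_{k_j}/4$.
\end{proof}

\end{document}
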